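# Exact asymptotics of the semidefinite relaxation for synchronization: a proof of the Javanmard–Montanari–Ricci-Tersenghi formula

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 2015, Javanmard, Montanari and Ricci-Tersenghi used the non-rigorous cavity method to predict the exact error of the standard semidefinite relaxation for $\mathbb Z_2$ and $U(1)$ synchronization. We prove their prediction at every signal-to-noise ratio above the threshold. We determine the limiting value of the program, and we show that every near-optimizer is close in Frobenius norm to a rank-one matrix with an explicit entry distribution. The result holds for any noise satisfying a Lindeberg condition. It also gives their predicted overlap for the stochastic block model as the degree diverges, however slowly. The result parallels the "signal plus Gaussian" description of spiked eigenvectors, and we use the blockwise two-moment transfer of Chen and Kunisky to treat several matrices at once.

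## 1. Introduction

### 1.1 The problem

Let $\mathbb F\in\{\mathbb R,\mathbb C\}$ and $\beta=\dim_{\mathbb R}\mathbb F$. We observe
$$Y=\frac\lambda n\,xx^*+W,\qquad x\in\mathbb F^n,\quad |x_i|=1 .$$
In the *Gaussian model*, $W$ is a GOE or GUE matrix with off-diagonal variance $1/n$. The standard relaxation of maximum likelihood is
$$\mathrm{SDP}(Y)=\max_{X\in\mathcal E_n}\operatorname{tr}(YX),\qquad \mathcal E_n=\{X\in \mathbb F^{n\times n}: X\succeq0,\ X_{ii}=1\}.$$
One estimates $x$ by the top eigenvector of an optimizer.

Let $Z$ be a standard $\mathbb F$-Gaussian, so $\mathbb E|Z|^2=1$. Given $(\mu,q,r)$, put $h=\mu+\sqrt q\,Z$. Define $\rho=\rho(h)>0$ and $u=u(h)$ by
$$\frac{|h|^2}{(\rho+r)^2}+\frac{1-q}{\rho^2}=1,\qquad u=\frac h{\rho+r}.\tag{1}$$
The cavity equations of Javanmard, Montanari and Ricci-Tersenghi [JMR] are
$$\mu=\lambda\,\mathbb E u,\qquad q=\mathbb E|u|^2,\qquad r=\mathbb E\Big[\frac1\rho-\frac{\operatorname{Re}(\bar Zu)}{\sqrt q}\Big].\tag{2}$$
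Call a solution *admissible* if $\mu>0$, $0<q<1$ and $r>0$.

The prediction of [JMR] is that the optimally scaled estimator has mean squared error $1-\mu^2/(\lambda^2q)$. In the real case, they also predict that its signs have overlap $1-2\Phi(-\mu/\sqrt q)$ with $x$, where $\Phi$ is the normal distribution function. They predict the same overlap for community detection in the large-degree limit.

### 1.2 Best previous results

- **Fixed $\lambda$.** In the real case, Montanari and Sen [MS] proved that $\mathrm{SDP}(Y)/n\to2$ for $\lambda\le1$. For $\lambda>1$ they proved that the value exceeds $2$ by some positive constant, and that a rounding of the optimizer has some positive overlap. They transferred this to the block model. They expected the eigenvalue bound $\lambda+1/\lambda$ not to be tight.
- **Correlation bounds.** Mei, Misiakiewicz, Montanari and Oliveira [MMMO] extended positive correlation to local maxima of large bounded rank $k$. They also proved the asymptotic bound $x^{\mathsf T}Xx/n^2\ge1-1/k-4/\lambda$.
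- **Large $\lambda$.** As $\lambda\to\infty$, Fei and Chen [FC] obtained the error $\exp(-(1-o(1))\lambda^2/2)$ for $\mathbb Z_2$. Gao and Zhang [GZ] obtained $(1+o(1))/(2\lambda^2)$ for $U(1)$. Zhang [Zh] bounded the distance from the maximum likelihood estimator by $\exp(-c\lambda^2)$.
- **Spectral estimators.** Chen and Kunisky [CK] obtained exact, universal entrywise asymptotics at fixed $\lambda$ for the top eigenvector of $Y$ itself.

To my knowledge, neither the limiting value of the SDP nor the limiting error of its estimator was known for any fixed $\lambda>1$.

### 1.3 Results

**Theorem 1.** For each $\mathbb F$ and each $\lambda>1$, the system (2) has exactly one admissible solution.

For this solution, write
$$U=u(h),\qquad V=\mathbb E[\rho+1/\rho].$$

We treat a fixed number $L\ge1$ of possibly dependent Hermitian matrices
$$Y^a=\tfrac{\lambda_a}{n}x^ax^{a*}+W^a$$
over fields $\mathbb F_a$. Here $\lambda_a>1$, and the $x^a$ are deterministic with $|x^a_i|=1$. The case $L=1$ is the original problem. View $\mathbf w_{ij}=(W^a_{ij})_{a\le L}$ as a real vector. Let $\Sigma/n$ be its covariance when the $W^a$ are independent GOE or GUE matrices.

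**Assumption A.** The $\mathbf w_{ij}$, $i<j$, are independent and centered, $\operatorname{tr}W^a/n\to0$ in probability, and
$$\sum_{i<j}\big\|\operatorname{Cov}(\mathbf w_{ij})-\Sigma/n\big\|=o(n),\qquad \sum_{i<j}\mathbb E\min(|\mathbf w_{ij}|^2,|\mathbf w_{ij}|^3)=o(n).$$

Let $V_a$ and $U^a$ correspond to $(\mathbb F_a,\lambda_a)$, with $U^1,\dots,U^L$ independent. Let $\pi_n$ be the empirical law of the tuples $(x_i^a)_a$, $i\le n$. For vectors $y^1,\dots,y^L$, let $\nu_n(y)$ be the empirical law of the pairs $\big((x_i^a)_a,(\overline{x_i^a}y_i^a)_a\big)$. Write $\mathcal W_1$ for the Wasserstein distance, and set
$$\operatorname{gap}_Y(X)=\big(\mathrm{SDP}(Y)-\operatorname{tr}(YX)\big)/n .$$
All limits of random quantities below are in probability.

**Theorem 2.** Under Assumption A:

1. $\mathrm{SDP}(Y^a)/n\to V_a$ for each $a$.
2. Let $X^a\in\mathcal E_n$ be any random matrices with $\operatorname{gap}_{Y^a}(X^a)\to0$. Then there are vectors $y^a$ with $|y_i^a|\le1$ such that
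$$\frac1n\|X^a-y^ay^{a*}\|_F\to0,\qquad \mathcal W_1\big(\nu_n(y),\ \pi_n\otimes\operatorname{Law}(U^1,\dots,U^L)\big)\to0 .$$

**Corollary 3 (the prediction of [JMR]).** Let $L=1$, let $X$ be as in Theorem 2, and let $v$ be its top eigenvector, normalized by $\sum_i|v_i|^2=n$. The largest eigenvalue of $X/n$ tends to $q$, the second largest tends to $0$, and
$$\min_{c\in\mathbb F}\frac1n\sum_i|cv_i-x_i|^2\to1-\frac{\mu^2}{\lambda^2q}.$$
If $\mathbb F=\mathbb R$, then
$$\Big|\frac1n\sum_ix_i\operatorname{sign}v_i\Big|\to1-2\Phi(-\mu/\sqrt q).\tag{3}$$
Moreover, $\operatorname{rank}X\to\infty$ and $V<\lambda+1/\lambda$.

**Corollary 4 (block model).** Let $x\in\{\pm1\}^n$ satisfy $\sum_i x_i=o(n)$. Join $i$ and $j$ independently with probability $a_\pm/n$ according as $x_ix_j=\pm1$, and let $A$ be the adjacency matrix. Put $\Delta=(a_++a_-)/2$, and suppose that
$$\Delta\to\infty,\qquad\Delta=o(n),\qquad\frac{a_+-a_-}{2\sqrt\Delta}\to\lambda>1 .$$
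Then (3) holds for the top eigenvector of any maximizer of $\operatorname{tr}(AX)$ over $\{X\in\mathcal E_n:X\mathbf1=0\}$. It also holds for any maximizer of $\operatorname{tr}((A-\frac\Delta n\mathbf1\mathbf1^{\mathsf T})X)$ over $\mathcal E_n$.

Since $\Delta$ may grow arbitrarily slowly, this includes the iterated limit $n\to\infty$, then $\Delta\to\infty$. We do not address the separate prediction of [JMR] for the threshold at a fixed finite degree.

**Corollary 5 (several frequencies).** Let $\gamma_1,\dots,\gamma_n$ be i.i.d. Haar elements of a finite cyclic group or of $U(1)$. Independently for $i<j$, let $O_{ij}=O_{ji}^{-1}$ equal $\gamma_i\gamma_j^{-1}$ with probability $\lambda/\sqrt n$, where $\lambda>1$, and a fresh Haar element otherwise.

Let $c_1,\dots,c_L$ be nontrivial characters, no two equal or conjugate. Take $\mathbb F_a=\mathbb R$ exactly when $c_a$ is real. Let $X^a$ solve the SDP for the matrix with off-diagonal entries $c_a(O_{ij})/\sqrt n$. Then the empirical law over $(i,j)$ of $\big((c_a(\gamma_i\gamma_j^{-1}))_a,(X^a_{ij})_a\big)$ converges weakly to the law of
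$$\big((c_a(\gamma))_a,\ (c_a(\gamma)\,U^a\,\overline{U'^a})_a\big).$$
Here $\gamma$ is Haar, $U'^a$ is a copy of $U^a$, and all these variables are independent.

### 1.4 Method and credit

The key idea of [CK] has two parts. First, Gaussian invariance shows that the outlier eigenvector is entrywise a multiple of the signal plus Gaussian noise. Second, a Lindeberg swap of whole blocks $\mathbf w_{ij}$, matching only two moments, transfers this to general noise. In particular, uncorrelated matrices behave as independent ones.

We use the second part to treat several matrices at once (Theorem 2 for $L>1$, and Corollary 5). The first part has an analogue for $Y-\Lambda$, where $\Lambda$ is the diagonal matrix of Lagrange multipliers. Its relevant eigenvector is the signal-plus-Gaussian vector $h$, divided entrywise by $\rho+r$. The theorems of [CK] do not apply directly, because $\Lambda$ depends on $W$ and there is no spectral gap.

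The main new ingredients are:

- a stability inequality valid for all $\lambda>1$ (Proposition 7);
- a matching primal construction (Section 3.3);
- a rigidity argument in which the constraint $X_{ii}=1$ replaces the spectral gap (Section 3.4).

We also use Bolthausen's iteration and Gaussian conditioning [Bo], and Celentano's idea of applying the Sudakov–Fernique inequality after conditioning [Ce]. The primal construction uses orthogonal increments in the spirit of [Mo]. The reduction to bounded rank and the soft maximum in Section 4 follow [MS]. The use of Grothendieck's inequality follows [GV].

## 2. The scalar equations

Identify $\mathbb F$ with $\mathbb R^\beta$. For now, let $\mu>0$, $0<q<1$ and $r\ge0$ be arbitrary. Put
$$b=\sqrt{1-q},\quad w=\frac1\rho,\quad f=|u|,\quad p=\frac\rho{\rho+r},\quad\omega=\frac w{\rho+r(1-f^2)} .$$
Equation (1) says that
$$f^2+b^2w^2=1,\qquad |h|=f\Big(r+\frac b{\sqrt{1-f^2}}\Big).\tag{4}$$
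Thus $\rho\ge b$, $f<1$, and $u$ is injective. The functions $f,\rho,p$ are nondecreasing in $|h|$. Also $pw^2\le\omega\le w^2$.

Let $f'$ be the derivative of $f$ in $|h|$. Differentiating (4) gives
$$f'=\frac{1-f^2}{\rho+r(1-f^2)}=pw-p\rho\,\omega f^2,\qquad\nabla w=-\omega u .$$
The Jacobian $Du$ is symmetric. Its radial eigenvalue is $f'$, and if $\beta=2$ its tangential eigenvalue is $pw$. Put $d=\beta^{-1}\operatorname{div}u$. Then
$$\beta w(w-d)=\beta w^2(1-p)+p\,\omega f^2,\qquad \beta(w-d)\ge w-f'\ge wf^2.\tag{5}$$

Gaussian integration by parts reads
$$\mathbb E[(h-\mu)\cdot F(h)]=(q/\beta)\,\mathbb E\operatorname{div}F(h).\tag{6}$$
Write $m=\mathbb Eu$, $g=\mathbb Ew$ and $\chi=\mathbb Ed$. By conjugation symmetry and (6), $m$ is real and $\mathbb E\bar Zu=\sqrt q\,\chi$. Using (4), the system (2) is therefore equivalent to
$$\mu=\lambda m,\qquad\mathbb Ew^2=1,\qquad r=g-\chi.\tag{7}$$

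Finally, let $t=\mathbb E[\operatorname{Re}h/|h|\;\big|\;|h|]$. Given $|h|$, the direction $\sigma$ of $h$ has density proportional to $\exp(\beta\mu|h|\operatorname{Re}\sigma/q)$. The derivative of a tilted mean in the tilt parameter is a variance. Hence $t$ increases with $|h|$, and $0\le t\le\beta\mu|h|/q$.

**Lemma 6.** For every $\lambda>1$, an admissible solution exists.

*Proof.* Write $\mu=a\sqrt q$ and $H=a+Z$, so that $h=\sqrt qH$. The system becomes
$$\mathbb E\frac{|H|^2}{(\rho+r)^2}=1,\qquad \Gamma:=\frac1a\,\mathbb E\frac{\operatorname{Re}H}{\rho+r}=\frac1\lambda,\qquad \Theta:=\mathbb E\Big[\frac1\rho-\frac{\operatorname{Re}\bar ZH}{\rho+r}\Big]-r=0.\tag{8}$$
These expressions extend continuously to $q=0$, where $\rho=1$.

By (4), $\rho+r$ is strictly increasing in $r$. So the first expectation in (8) decreases strictly to $0$ as $r\to\infty$. At $r=0$ it equals $1+(1-q)\psi(a,q)$, where
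$$\psi(a,q)=\mathbb E\frac{|H|^2-1}{1+q(|H|^2-1)} .$$
The function $\psi$ is strictly decreasing in $q$, and $\psi(a,0)=a^2$. It tends to $-\infty$ as $q\uparrow1$, because $\mathbb E|H|^{-2}=\infty$.

So $\psi(a,\cdot)$ has a unique zero $q_0(a)\in[0,1)$. For $a\ge0$ and $0\le q\le q_0(a)$, the first equation in (8) has a unique solution $r(a,q)\ge0$, which vanishes exactly when $q=q_0(a)$. By strict monotonicity, $q_0$ and $r$ are continuous. Also $q_0(0)=0$ and $r(0,0)=0$.

Substitute $r=r(a,q)$. For $a>0$ we have four boundary conditions.

- At $q=0$, we have $\Theta=-r^2/(1+r)<0$.
- At $q=q_0(a)$, we have $\Theta=\mathbb E(w-d)>0$ by (5).
- At $a=2\lambda$, Cauchy–Schwarz gives $\Gamma\le1/a<1/\lambda$.
- As $a\to0$, both $q$ and $r$ tend to $0$ uniformly. Since $\mathbb E|H|t=a$ and $t\le\beta a|H|$,
$$|\Gamma-1|\le\beta\,\mathbb E\big[|H|^2\,|(\rho+r)^{-1}-1|\big]\to0 .$$
So for some small $a_0>0$, we have $\Gamma>1/\lambda$ along the whole side $a=a_0$.

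Apply the Poincaré–Miranda theorem in the variables $(a,q/q_0(a))\in[a_0,2\lambda]\times[0,1]$. It gives a common zero of $\Gamma-1/\lambda$ and $\Theta$. The strict signs force $0<q<q_0(a)$, and hence $r>0$. ∎

The next inequality is what makes the dual certificate positive semidefinite.

**Proposition 7 (stability).** For an admissible solution, let $M=\mathbb E[wu]$, $N=\mathbb E[wf^2]$ and $A_*=1-(M/N)u$. Then
$$\mathbb E\big[w|A_*|^2\big]=g-\frac{M^2}N<\frac1\lambda .$$

*Proof.* We have $M=\mathbb E[wft]>0$. Put
$$M'=\mathbb E[\omega ft],\qquad J=\mathbb E\big[\beta w^2(1-p)+(1+p)\,\omega f^2\big].$$

*Step 1: two identities.* Note that $wh=u+rwu$. Apply (6) to the field $F=w$, pointing along the real axis. This gives $m+rM-\mu g=-(q/\beta)M'$, that is,
$$\mu(g-1/\lambda)=rM+(q/\beta)M' .$$
Next apply (6) to $F=wu$. This gives
$$q+rN-\mu M=q\,\mathbb E[wd]-(q/\beta)\,\mathbb E[\omega f^2].$$
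By $\mathbb Ew^2=1$ and (5), this says that $\mu M-rN=(q/\beta)J$. Combining the two identities,
$$\mu\Big(\frac1\lambda-g+\frac{M^2}N\Big)=\frac{qM}{\beta N}\Big(J-\frac{NM'}M\Big).$$
It remains to show that $J>NM'/M$.

Let $\tilde{\mathbb E}$ denote expectation under the probability measure $w^2\,d\mathbb P$. Put
$$\kappa=\min\big(\tilde{\mathbb E}f,\ \beta r/g\big)\in(0,1).$$
We use Chebyshev's association inequality: two increasing functions of $|h|$ have nonnegative covariance under any probability measure.

*Step 2: $NM'/M\le\kappa$.* Recall that $\omega\le w^2$, that $w$ decreases, and that $t$ and $f$ increase. Apply Chebyshev's inequality under the measures proportional to $wf\,d\mathbb P$ and $w\,d\mathbb P$. It gives
$$\frac{M'}M\le\frac{\mathbb E[w^2ft]}{\mathbb E[wft]}\le\frac{\mathbb E[w^2f]}{\mathbb E[wf]}\le\frac{\mathbb Ew^2}{\mathbb Ew}=\frac1g .$$
Since $N\le\mathbb E[wf]$, the third expression gives $NM'/M\le\tilde{\mathbb E}f$. By (5) and (7), $N\le\beta r$. So the last expression gives $NM'/M\le\beta r/g$.

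*Step 3: $J>\kappa$.* Let $\bar p=\tilde{\mathbb E}p$. Using $\omega\ge pw^2$, and then the inequalities of Chebyshev and Jensen,
$$J>\tilde{\mathbb E}[\beta(1-p)+pf^2]\ge\beta(1-\bar p)+\bar p\kappa^2 .$$
The function $p$ is concave in $\rho$, and $\tilde{\mathbb E}\rho=g$. So $\bar p\le g/(g+r)$, which gives $\beta(1-\bar p)\ge\bar p\,\beta r/g\ge\bar p\kappa$. Also $\beta(1-\bar p)\ge1-\bar p$. Averaging these two bounds with weights $1-\kappa$ and $\kappa$,
$$J>(1-\kappa)\bar p\kappa+\kappa(1-\bar p)+\bar p\kappa^2=\kappa .\qquad∎$$

## 3. Gaussian noise

Fix any admissible solution. Conjugating by $\operatorname{diag}(x)$, we may assume that $x=\mathbf1$. For vectors we use
$$\langle y,y'\rangle=\frac1n\sum_i\bar y_iy_i',\qquad\|y\|^2=\langle y,y\rangle,\qquad y\otimes y'=\frac1n\,yy'^* .$$
The constants $C,c>0$ depend only on $\mathbb F$, $\lambda$ and the solution. In particular, they do not depend on the parameters $\delta,k,\ell$ below. The notation $o(1)$ means convergence to $0$ in probability with those parameters fixed, and "w.h.p." means with probability tending to $1$. Recall that $\|W\|_{\rm op}\le3$ w.h.p.

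### 3.1 Building the matrix together with its eigenvector

Let $Z_1,\dots,Z_K$ be i.i.d. standard $\mathbb F$-Gaussians. An *adapted system* is an orthonormal family $B_1,\dots,B_K$ in $L^2$ in which each $B_j$ is a function of $Z_1,\dots,Z_{j-1}$.

Let $z_1,\dots,z_K\in\mathbb F^n$ be independent standard Gaussian vectors. For $A=A(Z_1,\dots,Z_K)\in L^2$, let $[A]$ be the vector with entries $A(z_{1,i},\dots,z_{K,i})$. By the law of large numbers, $\langle[A],[A']\rangle\to\mathbb E\bar AA'$.

Let $e_1,\dots,e_K$ be the Gram–Schmidt orthonormalization of $[B_1],\dots,[B_K]$, completed by a fixed rule if it degenerates. Then $e_j$ is a function of $z_1,\dots,z_{j-1}$, and $\|e_j-[B_j]\|=o(1)$. Let $P_j$ project onto $\{e_1,\dots,e_j\}^\perp$, and put
$$P=P_K,\qquad G=\sum_j z_j\otimes e_j .$$

**Lemma 8.** One can construct a GOE or GUE matrix $W$ such that
$$\|W-G-G^*-PW'P\|_{\rm op}=o(1),$$
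where $W'$ is a GOE or GUE matrix independent of the $z_j$.

*Proof.* Take independent real variables $\gamma_j\sim N(0,2/(\beta n))$, and set
$$H_j=(P_jz_j)\otimes e_j+e_j\otimes(P_jz_j)+\gamma_j\,e_j\otimes e_j .$$
Condition on $(z_i,\gamma_i)_{i<j}$. By orthogonal or unitary invariance, $H_j+P_jW'P_j$ has the same law as $P_{j-1}W'P_{j-1}$.

So the law of $\sum_{i\le j}H_i+P_jW'P_j$ does not depend on $j$. At $j=0$ this matrix is $W'$, and we define $W$ by taking $j=K$. Finally, $\gamma_j=o(1)$ and $\|P_jz_j-z_j\|=o(1)$. ∎

**Lemma 9.** For every $\delta>0$ there are an adapted system $B_1,\dots,B_k$ and a unit vector $\alpha\in\mathbb F^k$ with the following property. If $Z=\sum_j\alpha_jZ_j$ and $U=u(\mu+\sqrt qZ)$, then
$$\Big\|U-\sqrt q\sum_j\alpha_jB_j\Big\|_{L^2}\le\delta,\qquad U\notin\operatorname{span}(B_1,\dots,B_k).$$

*Proof.* Start from the constant $U_1=\sqrt q$. Given linearly independent $U_1,\dots,U_j$, let $B_1,\dots,B_j$ be their orthonormalization. Write $U_j=\sum_{i\le j}c_{ji}B_i$, and put
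$$\Gamma_j=\sum_{i\le j}c_{ji}Z_i,\qquad U_{j+1}=u(\mu+\Gamma_j).$$
Then $\mathbb E\bar\Gamma_i\Gamma_j=\mathbb E\bar U_iU_j$. By induction and (2), $\mathbb E|U_j|^2=q$ for all $j$. Since $c_{jj}\ne0$ and $u$ is injective, $U_{j+1}$ is not a function of $Z_1,\dots,Z_{j-1}$. So linear independence persists.

By induction and conjugation symmetry, the correlation $\varrho$ of $\Gamma_{j-1}$ and $\Gamma_j$ is real. Expand $u$ in Hermite polynomials and use $1-\varrho^i\le i(1-\varrho)$. This gives
$$\mathbb E|U_{j+1}-U_j|^2\le\beta^{-1}\mathbb E\|Du\|_F^2\cdot\mathbb E|\Gamma_j-\Gamma_{j-1}|^2\le\mathbb E[p^2w^2]\cdot\mathbb E|U_j-U_{j-1}|^2 .$$
Since $r>0$, we have $\mathbb E[p^2w^2]<\mathbb Ew^2=1$. Take $k$ large and $\alpha_i=c_{ki}/\sqrt q$, so that $U=U_{k+1}$. ∎

### 3.2 The dual certificate

Build $W$ from the system of Lemma 9, and let $h=\mu+\sqrt qZ$ with $Z$ as in that lemma. In matrix expressions, $h$ and $u$ denote the vectors $[h]$ and $[U]$. Real functions of $h$, such as $\rho$, denote the corresponding diagonal matrices. Let $\Pi$ be the projection onto $u^\perp$, and set
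$$S=\rho+gI-Y,\qquad\varphi=f^2-\mathbb E[w^2f^2],\qquad K_0=1+2/\sqrt q .$$
With $Z'$ a standard Gaussian independent of $h$, define
$$\tau(s)=\big\|(s\,w|Z'|-K_0)_+\big\|_{L^2}.$$
This function is continuous and nondecreasing, and it is positive for $s>0$.

**Proposition 10.** For all small $\delta$, the following hold w.h.p.

- **(a)** $\|Su\|\le C\delta$.
- **(b)** $\Pi(S+\varepsilon\varphi)\Pi\succeq-C\delta I$ for $\varepsilon\in\{0,\pm\sqrt\delta\}$.
- **(c)** $\langle y,Sy\rangle\ge c\,\tau(\|y\|)^2-C\delta$ for all $y\perp u$ with $\|y\|\le1$ and $\max_i|y_i|\le K_0$.

Part (a) also holds if $W$ is built from any longer adapted system extending $B_1,\dots,B_k$.

*Proof.* **Part (a).** Put $\tilde u=\sqrt q\sum_{j\le k}\alpha_je_j$. Then
$$\|u-\tilde u\|\le\delta+o(1),\qquad P\tilde u=0,\qquad G\tilde u=h-\mu\mathbf1 .$$
Gaussian regression gives $\mathbb E\bar Z_jU=\alpha_j\sqrt q\,\chi$, where $\alpha_j=0$ for $j>k$. So $G^*u=\chi\tilde u+o(1)$.

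The matrices $G$ and $W'$ have operator norm at most $3$ w.h.p. By Lemma 8,
$$\|Wu-(h-\mu\mathbf1+\chi u)\|\le C\delta .$$
Also $\lambda\langle\mathbf1,u\rangle\to\mu$. Hence $Su$ is within $C\delta$ of $(\rho+g-\chi)u-h$, which is zero by (1) and (7).

**Parts (b) and (c).** Put
$$\rho_\varepsilon=\rho+\varepsilon\varphi,\qquad w_\varepsilon=1/\rho_\varepsilon,\qquad g_\varepsilon=\mathbb Ew_\varepsilon .$$
Since $\mathbb E[w^2\varphi]=0$, we have $|g_\varepsilon-g|\le C\delta$. By Proposition 7, there is $c_0>0$ such that, for all small $\delta$,
$$\rho_\varepsilon\ge b/2,\qquad\lambda\,\mathbb E[w_\varepsilon|A_*|^2]\le1-2c_0.\tag{9}$$

*Step 1: Gaussian comparison.* Let $z_{k+1}$ be a fresh standard Gaussian vector. Let $\mathcal K$ be a nonempty compact subset of the unit ball, and let $\Psi$ be continuous. Both may depend on $z_1,\dots,z_k$. We claim that
$$\sup_{y\in\mathcal K}\big[\langle Py,W'Py\rangle+\Psi(y)\big]\le\sup_{y\in\mathcal K}\big[2\|Py\|\operatorname{Re}\langle z_{k+1},Py\rangle+\Psi(y)\big]+o(1).\tag{10}$$

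Condition on $z_1,\dots,z_k$, and write $v=Py$ and $v'=Py'$. The increments of the two Gaussian processes have variances
$$\frac2{\beta n}\|v\otimes v-v'\otimes v'\|_F^2\qquad\text{and}\qquad\frac4{\beta n}\big\|\,\|v\|v-\|v'\|v'\big\|^2 .$$
The second exceeds the first by
$$\frac2{\beta n}\Big[(\|v\|^2-\|v'\|^2)^2+2\big|\,\|v\|\|v'\|-\langle v,v'\rangle\big|^2\Big]\ge0 .$$
The Sudakov–Fernique inequality says that, of two Gaussian processes with equal means, the one with larger increment variances has the larger expected supremum. Both suprema have conditional variance $O(1/n)$ by Gaussian concentration. This proves (10).

For $\theta\in\mathbb F^{k+1}$, write $z(\theta)=\sum_j\theta_jz_j$. Put
$$\theta(y)=\big(\langle e_1,y\rangle,\dots,\langle e_k,y\rangle,\|Py\|\big),$$
a vector of length $\|y\|$. We have $\|Pz_{k+1}-z_{k+1}\|=o(1)$. So Lemma 8 and (10) allow us to replace $\langle y,Wy\rangle$ by $2\operatorname{Re}\langle z(\theta(y)),y\rangle$ when bounding such suprema from above.

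It therefore suffices to prove the lower bounds in (b) and (c), for $y\perp u$ with $\|y\|\le1$, for the function
$$Q(y)=\langle y,\rho_\varepsilon y\rangle+g_\varepsilon\|y\|^2-2\operatorname{Re}\langle z(\theta(y)),y\rangle-\lambda|\langle\mathbf1,y\rangle|^2 .$$

*Step 2: completing the square.* Let $s=\|y\|$. The component of $\theta(y)$ along $(\alpha,0)$ is $\langle\tilde u,y\rangle/\sqrt q$. Its modulus is at most $C\delta$, since $y\perp u$. So there is a unit vector $\theta'\perp(\alpha,0)$ with $|\theta(y)-s\theta'|\le C\delta$. Put $\zeta=z(\theta')$. W.h.p. $\|z(\theta)\|\le2|\theta|$ for all $\theta$, so $\|z(\theta(y))-s\zeta\|\le C\delta$.

For each fixed $\theta'$, the variable $\sum_j\theta'_jZ_j$ is standard Gaussian and independent of $h$. Hence
$$\langle\zeta,w_\varepsilon\zeta\rangle\to g_\varepsilon,\qquad\langle[A_*],w_\varepsilon\zeta\rangle\to0,\qquad\|(sw|\zeta|-K_0)_+\|\to\tau(s).\tag{11}$$
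These limits are uniform in $(\theta',s)$. Indeed, the parameters range over a fixed compact set, and the quantities are uniformly Lipschitz in them w.h.p.

Put $v=y-sw_\varepsilon\zeta$. Since $y\perp u$,
$$\langle\mathbf1,y\rangle=\langle[A_*],y\rangle=\langle[A_*],v\rangle+o(1).$$
By (11), Cauchy–Schwarz and (9), w.h.p. and uniformly in $y$,
$$Q(y)\ge\langle v,\rho_\varepsilon v\rangle-\lambda|\langle[A_*],v\rangle|^2-C\delta\ge c_0\langle v,\rho_\varepsilon v\rangle-C\delta .$$
This proves (b). If $\varepsilon=0$ and $\max_i|y_i|\le K_0$, then
$$\|v\|\ge\|(sw|\zeta|-K_0)_+\|=\tau(s)+o(1),$$
which proves (c). ∎

### 3.3 The value

**Upper bound.** By (a), $\|S-\Pi S\Pi\|_{\rm op}\le C\delta$. So (b) gives $S\succeq-C\delta I$. For all $X\in\mathcal E_n$,
$$\operatorname{tr}(YX)/n=V+o(1)-\operatorname{tr}(SX)/n,\tag{12}$$
where the $o(1)$ term does not depend on $X$. Hence $\mathrm{SDP}(Y)/n\le V+C\delta$ w.h.p.

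**Lower bound.** Fix $\ell$, and extend the adapted system as follows. Let $B_{k+1}$ be the normalized component of $U$ orthogonal to $B_1,\dots,B_k$. Then let
$$B_{j+1}=w(h)Z_j\qquad(k<j\le k+\ell^2).$$
The extended system is adapted, and it is orthonormal because $\mathbb Ew^2=1$. Build $W$ from it.

Split $\{k+1,\dots,k+\ell^2\}$ into intervals $I_1,\dots,I_\ell$ of length $\ell$. Put
$$\zeta_a=\ell^{-1/2}\sum_{j\in I_a}z_j,\qquad y_a=w\zeta_a .$$
Then $Py_a=o(1)$ and $Gy_a=\ell^{-1/2}\sum_{j\in I_a}z_{j+1}+o(1)$. Therefore
$$\langle y_a,Yy_a\rangle\ge\langle y_a,Wy_a\rangle=2g(1-1/\ell)+o(1).$$

Let $\xi_i=(\zeta_{1,i},\dots,\zeta_{\ell,i})$, a standard Gaussian vector in $\mathbb F^\ell$. Let $\sigma$ and $\sigma'$ be the matrices with rows
$$\sigma_i=(u_i,\ bw_i\xi_i/|\xi_i|),\qquad\sigma'_i=(u_i,\ bw_i\xi_i/\sqrt\ell).$$
By (4), $\sigma\sigma^*\in\mathcal E_n$. Also
$$\|\sigma-\sigma'\|_F^2/n\to b^2\,\mathbb E(1-|\xi_1|/\sqrt\ell)^2\le2/\ell .$$
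Using $\|Y\|_{\rm op}\le C$ and (a), we get w.h.p.
$$\frac{\mathrm{SDP}(Y)}n\ge\langle u,Yu\rangle+\frac{b^2}\ell\sum_a\langle y_a,Yy_a\rangle-\frac C{\sqrt\ell}\ge\mathbb E[\rho f^2]+gq+2gb^2-C\delta-\frac C{\sqrt\ell}.$$
By (4), $\mathbb E[\rho f^2]=\mathbb E\rho-b^2g$. So the main term equals $\mathbb E\rho+g=V$.

The law of $Y$ does not depend on $\delta$ or $\ell$. We conclude that
$$\mathrm{SDP}(Y)/n\to V.\tag{13}$$

### 3.4 Rigidity of near-optimizers

**Proposition 11.** Let $\eta>0$, let $\delta$ be sufficiently small, and build $W$ as in Section 3.2. Then w.h.p. every $X\in\mathcal E_n$ with $\operatorname{tr}(YX)/n\ge V-\delta$ satisfies $\|X-uu^*\|_F\le\eta n$.

*Proof.* Put $T=X/n$, so that $\operatorname{tr}T=1$. By (12), $\operatorname{tr}(ST)\le2\delta$.

*Step 1: there is no second large eigenvalue.* Let $s^2=\|\Pi T\Pi\|_{\rm op}$, and suppose $s>0$. Choose a unit vector $v\perp u$ with $\Pi Tv=s^2v$, and put $y^0=Tv/s$.

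By Cauchy–Schwarz, $y^0\otimes y^0\preceq T$. Comparing diagonal entries gives $|y_i^0|\le1$. Since $S+C\delta I\succeq0$, we also get
$$\langle y^0,Sy^0\rangle\le\operatorname{tr}\big((S+C\delta I)T\big)\le C\delta .$$
So the vector $y=\Pi y^0=sv$ satisfies
$$\max_i|y_i|\le1+1/\|u\|\le K_0,\qquad\langle y,Sy\rangle\le C\delta .$$
By (c), $\tau(s)^2\le C\delta$. Hence $s\le s_\delta$ for a deterministic $s_\delta$ that tends to $0$ with $\delta$.

Now decompose
$$T=\vartheta\,u\otimes u+R+\Pi T\Pi,$$
where $0\le\vartheta\le\|u\|^{-2}$ and $R$ consists of the two off-diagonal blocks. Since $T\succeq0$ has trace one,
$$\operatorname{rank}R\le2,\qquad\|R\|_{\rm op}\le s,\qquad\|\Pi T\Pi\|_F\le s .$$

*Step 2: $\vartheta$ is close to $1$.* Pair (b) with $T$ for both signs of $\varepsilon=\pm\sqrt\delta$. Since $\operatorname{tr}(\Pi S\Pi T)\le C\delta$, this gives
$$|\operatorname{tr}(\varphi\,\Pi T\Pi)|\le C\sqrt\delta .$$
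Also $|\operatorname{tr}(\varphi R)|\le2s$. The constraint $X_{ii}=1$ gives $\operatorname{tr}(\varphi T)=\mathbb E\varphi+o(1)$. Finally, $\operatorname{tr}(\varphi\,u\otimes u)=\mathbb E[\varphi f^2]+o(1)$.

By (4) and $\mathbb E[w^2\varphi]=0$,
$$\mathbb E[\varphi f^2]=\mathbb E\varphi=\operatorname{Var}(f^2)/b^2>0 .$$
Therefore $|\vartheta-1|\le C(s_\delta+\sqrt\delta)$. It follows that $\|T-u\otimes u\|_F\le C(s_\delta+\sqrt\delta)$. ∎

**Proof of Theorem 1.** Existence is Lemma 6. For uniqueness, let $X$ be an optimizer in the Gaussian model. By (13) and Proposition 11, every admissible solution satisfies
$$\|X\|_{\rm op}/n\to q,\qquad\mathbf1^*X\mathbf1/n^2\to(\mu/\lambda)^2 .$$
So $q$ and $\mu$ are determined by $\lambda$. The first equation of (8) then determines $r$. ∎

## 4. Universality

The diagonal of $W^a$ adds the same constant $\operatorname{tr}W^a$ to the objective at every point of $\mathcal E_n$. So we may set it to zero.

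**Lemma 12 (block Lindeberg swap).** Fix $K$. Let $\mathcal T_n$ be a deterministic nonempty set of at most $e^{Kn}$ real affine functions
$$T(\mathbf w)=T_0+\sum_{i<j}T_{ij}\cdot\mathbf w_{ij},\qquad|T_{ij}|\le K .$$
There is a deterministic sequence $a_n$ such that $n^{-1}\max_TT(\mathbf w)-a_n\to0$, both under Assumption A and for independent GOE or GUE matrices.

*Proof.* The function $F_\theta=\theta^{-1}\log\sum_Te^{\theta T}$ is within $Kn/\theta$ of the maximum. Its second and third derivatives in any one block are bounded in terms of $\theta$, $K$ and $L$.

Replace the blocks by Gaussian blocks one at a time. At each step, expand to second order around the zero block. The first-order terms have mean zero, and the remainder is $O(\min(|\mathbf w_{ij}|^2,|\mathbf w_{ij}|^3))$. So the total change in $\mathbb EF_\theta$ is at most a constant times
$$\sum_{i<j}\Big(\|\operatorname{Cov}(\mathbf w_{ij})-\Sigma/n\|+\mathbb E\min(|\mathbf w_{ij}|^2,|\mathbf w_{ij}|^3)+n^{-3/2}\Big)=o(n).$$
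Since $\theta$ is arbitrary, the two expected maxima differ by $o(n)$. By the Efron–Stein inequality, each maximum has variance at most $K^2\sum_{i<j}\mathbb E|\mathbf w_{ij}|^2=O(n)$. ∎

Define
$$\|Y\|_{\rm G}=\sup\Big|\sum_{i,j}Y_{ij}\,(\sigma_i,\sigma_j')\Big|,$$
where the $\sigma_i$ and $\sigma'_j$ range over the unit ball of a Hilbert space with inner product $(\cdot,\cdot)$. Grothendieck's inequality, applied to real and imaginary parts, bounds $\|W\|_{\rm G}$ by an absolute constant times
$$\max_{s,s'\in\{\pm1\}^n}\operatorname{Re}(s^{\mathsf T}Ws')+\max_{s,s'\in\{\pm1\}^n}\operatorname{Im}(s^{\mathsf T}Ws') .$$
For Gaussian noise, each maximum is at most $3n$ w.h.p. The spike contributes at most $\lambda_an$. So by Lemma 12, under Assumption A,
$$\|Y^a\|_{\rm G}\le Cn\quad\text{w.h.p.}\tag{14}$$

Put $\operatorname{dist}(X,X')=n^{-2}\sum_{i,j}|X_{ij}-X'_{ij}|$. For matrices with entries bounded by $1$,
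$$\operatorname{dist}(X,X')\le\|X-X'\|_F/n\le\sqrt{2\operatorname{dist}(X,X')} .$$

**Lemma 13.** For each $\varepsilon\in(0,1)$ there is a deterministic set $\mathcal N\subset\mathcal E_n$ of size at most $C_\varepsilon^n$ with the following property. For every Hermitian $Y$ and every $X\in\mathcal E_n$, some $X'\in\mathcal N$ satisfies
$$\operatorname{gap}_Y(X')+\operatorname{dist}(X,X')\le\operatorname{gap}_Y(X)+2\varepsilon\|Y\|_{\rm G}/n+3\varepsilon .$$

*Proof.* Let $k=\lceil8/\varepsilon^2\rceil$, and fix a finite $(\varepsilon/2)$-net of the unit sphere of $\mathbb F^k$. Let $\mathcal N$ consist of all $\sigma\sigma^*$ such that the rows of $\sigma$ lie in this net.

Let $\xi$ be an $n\times k$ matrix with i.i.d. centered $\mathbb F$-Gaussian columns of covariance $X/k$. Its rows satisfy $\mathbb E\,\xi_i\xi_j^*=X_{ij}$. Let $\sigma_i$ be a net point nearest to $\xi_i/|\xi_i|$, and put $X'=\sigma\sigma^*$. Then $\mathbb E|\sigma_i-\xi_i|^2\le\varepsilon^2$.

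Viewing $\sigma_i$ and $\xi_i$ as unit vectors in $L^2$ gives
$$|\operatorname{tr}Y(\mathbb EX'-X)|\le2\varepsilon\|Y\|_{\rm G}.$$
Also $\mathbb E|X'_{ij}-X_{ij}|\le2\varepsilon+\sqrt{3/k}\le3\varepsilon$. So the claimed inequality holds in expectation, and hence for some realization of $X'$. ∎

**Proof of Theorem 2.** By Lemma 13 and (14), restricting to $\mathcal N$ changes $\mathrm{SDP}(Y^a)/n$ by at most $C\varepsilon$ w.h.p. This holds in both the Gaussian and the general model. Part 1 now follows from Lemma 12 and (13).

For a tuple $X=(X^a)_a$, define
$$\operatorname{Val}(X)=\frac1n\sum_a\operatorname{tr}(Y^aX^a)$$
and
$$D(X)=\min_{y:\,|y^a_i|\le1}\Big\{\sum_a\operatorname{dist}(X^a,y^ay^{a*})+\mathcal W_1\big(\nu_n(y),\pi_n\otimes\operatorname{Law}(U^1,\dots,U^L)\big)\Big\}.$$
The function $D$ is deterministic, and it is $1$-Lipschitz for $\sum_a\operatorname{dist}$. We must show that $D(X)\to0$. Fix $\eta>0$.

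First take independent Gaussian matrices, built by independent copies of the construction in Section 3.2. The tuples $(u_i^a)_a$ are i.i.d. copies of $(U^a)_a$. So for $y_i^a=x_i^au_i^a$, the Wasserstein term tends to $0$ by the law of large numbers on a compact space. By (13) and Proposition 11, there is $\delta>0$ such that, w.h.p. in the Gaussian model,
$$D(X')>\eta\quad\Longrightarrow\quad\operatorname{Val}(X')\le\sum_aV_a-\delta\qquad\text{for all feasible tuples }X'.\tag{15}$$

Let $\mathcal B$ be the deterministic set of tuples $X'$ from the sets of Lemma 13 with $D(X')>\eta$. By (15) and Lemma 12, w.h.p. under Assumption A, every $X'\in\mathcal B$ satisfies
$$\operatorname{Val}(X')\le\sum_aV_a-\delta/2 .$$

Now let $X$ be the tuple in the theorem. By Lemma 13, (14) and part 1, w.h.p. there is a tuple $X'$ from those sets with
$$\operatorname{Val}(X')\ge\sum_aV_a-C\varepsilon,\qquad\sum_a\operatorname{dist}(X^a,X'^a)\le C\varepsilon .$$
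Here $C$ does not depend on $\varepsilon$. Choose $\varepsilon$ with $C\varepsilon<\min(\delta/2,\eta)$. Then $X'\notin\mathcal B$, so $D(X)\le2\eta$ w.h.p. ∎

## 5. Proofs of the corollaries

**Corollary 3.** Theorem 2 gives
$$\|X/n-y\otimes y\|_{\rm op}\to0,\qquad\|y\|^2\to q,\qquad\langle x,y\rangle\to m=\mu/\lambda .$$
The eigenvalue claims follow from Weyl's inequality. Since $\operatorname{tr}X=n$ and $q<1$, the rank diverges.

By the Davis–Kahan theorem, $\|v-y/\sqrt q\|\to0$ for a suitable phase of $v$. The minimum in the statement equals $1-|\langle x,v\rangle|^2$, which tends to $1-m^2/q$. In the real case, $U$ has no atom at $0$ and $\operatorname{sign}U=\operatorname{sign}h$. This gives (3).

Finally, $\mathbb E[(\rho+r)f^2]=\mathbb E\,\bar hu=\mu m+q\chi$. Together with (4) and (7), this gives
$$V=\lambda m^2+2q\chi+2g(1-q).$$
Bessel's inequality gives $m^2+q\chi^2\le q$, and $g\le1$ because $\mathbb Ew^2=1$. Hence
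$$V\le q\big(\lambda(1-\chi^2)+2\chi\big)+2(1-q)\le q(\lambda+1/\lambda)+2(1-q)<\lambda+1/\lambda .\qquad∎$$

**Corollary 4.** Let $Y=(A-\frac\Delta n\mathbf1\mathbf1^{\mathsf T})/\sqrt\Delta$. Its off-diagonal entries have mean $(\lambda+o(1))x_ix_j/n$ and variance $(1+o(1))/n$. Their third absolute central moments are $O(1/(n\sqrt\Delta))$. Also $\operatorname{tr}Y=o(n)$.

The $o(1)$ in the mean changes the objective by $o(n)$, uniformly on $\mathcal E_n$. So Theorem 2 and Corollary 3 apply to all near-optimizers of $\mathrm{SDP}(Y)$. This settles the second program.

When $X\mathbf1=0$, we have $\operatorname{tr}(YX)=\operatorname{tr}(AX)/\sqrt\Delta$. So for the first program, it suffices to find one near-optimizer of $\mathrm{SDP}(Y)$ with $X\mathbf1=0$.

Let $X=\sigma\sigma^{\mathsf T}$ be an optimizer. Let $\bar\sigma$ be the mean of the rows $\sigma_i$, and put $\varepsilon=|\bar\sigma|$. By Theorem 2 and $\sum_ix_i=o(n)$,
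$$\varepsilon^2=\mathbf1^{\mathsf T}X\mathbf1/n^2\to0 .$$
If $\varepsilon=0$ we are done. Otherwise, the vectors $\sigma_i'=(1-2\varepsilon)(\sigma_i-\bar\sigma)$ sum to zero, and
$$l_i^2:=1-|\sigma_i'|^2\in[\varepsilon,6\varepsilon].$$
For $n\ge4$, no $l_i$ exceeds the sum of the others. So there are planar vectors of lengths $l_i$ that sum to zero.

Appending them to the $\sigma_i'$ gives unit vectors that sum to zero, each within $C\sqrt\varepsilon$ of $(\sigma_i,0)$. By (14), the objective changes by at most $C\sqrt\varepsilon\,n$. ∎

**Corollary 5.** Condition on the $\gamma_i$, and put $x_i^a=c_a(\gamma_i)$. The off-diagonal entries have mean $\lambda x^a_i\overline{x^a_j}/n$ and modulus $n^{-1/2}$.

By orthogonality of characters, as in [CK, Section 5], the blocks have covariance $\Sigma/n+O(n^{-3/2})$. So Assumption A holds. Almost surely, $\pi_n$ converges to the law of $(c_a(\gamma))_a$. Now apply Theorem 2 to two independent uniformly random indices $i$ and $j$. ∎
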